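\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[text={33pc,605pt},centering]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bB}{\mathbf B}
\newcommand{\bS}{\mathbf S}
\newcommand{\bbA}{\mathbb A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\om}{\omega}
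\newcommand{\ve}{\varepsilon}
\newcommand{\md}{\mathrm d}
\newcommand{\mD}{\mathrm D}
\newcommand{\cl}[1]{[\![#1]\!]}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks[2]

\begin{document}

\title[Rough walks at the exact variation gauge]{Rough Walks in Random Conductances:\\ the Exact Range of the Quenched Invariance Principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the variation topologies in which the It\^o lift of a random walk among stationary ergodic conductances satisfies the quenched invariance principle. Conductances may vanish and jumps may be long. The only moment assumed is the mean square jump rate, and it is necessary. An integral test attaches an index $\kappa(\psi)\in[0,\infty]$ to every convex gauge $\psi$. If the limiting covariance is not zero, the lifted walk converges in $\psi$-variation if and only if $\kappa(\psi)=0$, and its $\psi$-variation norms are tight if and only if $\kappa(\psi)<\infty$. The first class contains every gauge with $\psi(r)=o(r^2/\log\log(1/r))$. For the critical gauges, Taylor's among them, the norms converge in law, the corrector still vanishes, and we compute the exact small-scale variation of both levels of the lift.
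\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to find out how far the quenched invariance principle for lifted random walks in random conductances extends, both in the assumptions on the environment and in the strength of the topology.

B\"aumler, Berger, Orenshtein and Slowik \cite{BBOS} proved that the It\^o lift of the walk converges in $p$-variation, for every $p>2$, to a Brownian rough path with an area anomaly. Their annealed theorem needs only a finite mean square jump rate. Their quenched theorem \cite[Theorem~2.4]{BBOS} also assumes that the corrector is the gradient of a stationary potential with $2+\epsilon$ moments.

We remove the second assumption, and we replace the powers $r^p$ by an arbitrary gauge $\psi$. Powers do not see the true regularity of the limit. By a theorem of Taylor \cite{Ta}, the exact variation of Brownian motion is measured by $r^2/\log\log(1/r)$. We show that the quenched invariance principle holds all the way up to this threshold and fails at it, and we describe what happens at the threshold. Thus the walk has the variation regularity of its limit, with the same constant, however degenerate the environment is.

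The difficulty is that the margin at the threshold is only an iterated logarithm. One needs Gaussian tail bounds on all small scales at once. Such bounds come from time reversal, which is available for the stationary walk but not in a fixed environment. We proceed in three steps. First, a time change makes the corrector approximable by gradients uniformly in the environment. It gives a martingale approximation of both levels whose errors are summable over dyadic time scales. Second, a counting lemma bounds the number of time intervals on which the walk moves unusually fast. Where the approximation is accurate, we count under the quenched law. Where it is not, we count under the stationary law, and the bound carries the summable error as a factor, so that it holds in almost every environment. Third, a Lipschitz approximation of the Carnot--Carath\'eodory norm gives the exact constant.

In the Skorohod topology, the annealed theory is due to Kipnis and Varadhan \cite{KV} and to De Masi, Ferrari, Goldstein and Wick \cite{DFGW}. Quenched results for elliptic conductances and percolation clusters were proved in \cite{SS,BB,MP}. For ergodic nearest-neighbor conductances, first moments of $\om(e)$ and $1/\om(e)$ suffice if $d\le2$, see Biskup \cite{Bi}. In higher dimensions, moments of orders $p$ and $q$ were shown to suffice by Andres, Deuschel and Slowik \cite{ADS} if $1/p+1/q<2/d$, and by Bella and Sch\"affner \cite{BS} if $1/p+1/q<2/(d-1)$. Long jumps were treated by Biskup, Chen, Kumagai and Wang \cite{BCKW} and by Andres and Slowik \cite{AS}, with inverse moments of order larger than $d/2$. Without a first moment the quenched principle can fail while the annealed one holds \cite{BBT}. For general reversible chains, quenched results under conditions stronger than that of Kipnis and Varadhan can be found in \cite{CP}. None of these works covers our setting, even in the Skorohod topology, so we prove that statement along the way.

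Rough invariance principles for random walks and semimartingales go back to \cite{BFH,CF}. The annealed one for elliptic conductances is due to Deuschel, Orenshtein and Perkowski \cite{DOP}. Friz and Oberhauser \cite{FO} showed that the Brownian rough path has finite variation in Taylor's gauge. For sums of independent variables, Lewko and Lewko \cite{LL} found the exact growth of the square variation.

Several of our tools are borrowed. The resolvent approximation is from \cite{KV}. The forward--backward decomposition is from Lyons and Zheng \cite{LZ}, and its use for the second level is from \cite{DOP}. Auxiliary speed measures were used for quenched problems in \cite{BM,BCKW}. The separation of fast intervals from ordinary ones, and the covering argument for the lower bound, are Taylor's \cite{Ta}. The exponential inequality that handles jumps is Delyon's \cite{De}.

\subsection{The model}
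Let $d\ge1$. An environment is a family $\om(x,y)=\om(y,x)\in[0,\infty)$, $x,y\in\Z^d$, with $\om(x,x)=0$. The translations act by $(\tau_z\om)(x,y)=\om(x+z,y+z)$. Clusters are the connected components of the graph of edges with positive conductance. Under $P_0^\om$, the walk $X$ starts at $0$ and jumps from $x$ to $y$ at rate $\om(x,y)$. Let $\mathbb P$ be the law of $\om$.

\begin{assumption}\label{ass}\leavevmode
\begin{enumerate}[(i)]
\item $\mathbb P$ is stationary and ergodic under translations.
\item Almost surely there is exactly one infinite cluster $\mathcal C_\infty$.
\item $\EE\big[\sum_x\om(0,x)|x|^2\big]<\infty$, where $\EE$ is the expectation under $\PP=\mathbb P(\,\cdot\mid 0\in\mathcal C_\infty)$.
\end{enumerate}
\end{assumption}

This is implied by the hypothesis of the annealed theorem of \cite{BBOS}. It is in force throughout, except in Proposition~\ref{prop:necessary}. ``Almost every $\om$'' refers to $\PP$.

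\subsection{Harmonic coordinates and the corrector}
A \emph{field} is a measurable function $F(\om,x)$ with values in a Euclidean space. Put
\[
\nu(F)=\EE\Big[\sum_x\om(0,x)F(\om,x)\Big],\qquad \|F\|^2=\nu(|F|^2).
\]
The finite measure $\nu$ is invariant under $(\om,x)\mapsto(\tau_x\om,-x)$. A \emph{flow} is a field in $L^2(\nu)$ that changes sign under this map. Examples are $\Pi(\om,x)=x$ and the gradients $\mD f(\om,x)=f(\tau_x\om)-f(\om)$ of bounded functions. The \emph{corrector} $\chi$ is the orthogonal projection of $\Pi$ onto the closure of these gradients, and $\Phi=\Pi-\chi$. Both are flows. As in \cite{BBOS}, set
\[
\Sigma^2=\nu(\Phi\otimes\Phi),\qquad \Gamma=-\tfrac12\,\nu(\chi\otimes\chi),
\]
so that $\nu(\Pi\otimes\Pi)=\Sigma^2-2\Gamma$. Let $\Sigma$ be the nonnegative square root of $\Sigma^2$.

\subsection{Variation topologies for rough walks}
For a path we write $X_{s,t}=X_t-X_s$ and $\Delta X_u=X_u-X_{u-}$. Fix $T>0$. The rescaled \emph{lifted walk} $\bX^n=(X^n,\mathbb X^n)$ and its prospective limit $\bB$ are given on $[0,T]$ by
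\begin{gather*}
X^n_t=n^{-1/2}X_{nt},\qquad \mathbb X^n_{s,t}=\sum_{s<u\le t}X^n_{s,u-}\otimes\Delta X^n_u,\\
\bB_{s,t}=\Big(B_{s,t},\ \int_s^tB_{s,u}\otimes\md B_u+(t-s)\Gamma\Big).
\end{gather*}
Here $B$ is a Brownian motion with covariance $\Sigma^2$, and the integral is It\^o's. For a pair consisting of a vector and a matrix we put $|(x,a)|=|x|+|a|^{1/2}$, with Euclidean norms on the right.

A \emph{gauge} is a convex function $\psi:[0,\infty)\to[0,\infty)$ that vanishes exactly at $0$. For a function $\Xi$ of two time variables let
\[
V_\psi(\Xi)=\sup\sum_{[s,t]}\psi(|\Xi_{s,t}|),\qquad \|\Xi\|_\psi=\inf\{b>0:V_\psi(|\Xi|/b)\le1\}.
\]
The supremum is over finite families of non-overlapping subintervals of the time interval. We write $V^\delta_\psi$ if only intervals of length less than $\delta$ are allowed, and $V^\delta_\psi(\Xi;[a,b])$ to specify the time interval. These functionals are lower semicontinuous under pointwise convergence, and on $[0,T]$
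\begin{equation}\label{eq:long}
V_\psi(\Xi)\le V_\psi^\delta(\Xi)+(T/\delta)\,\psi(\sup|\Xi|).
\end{equation}
The \emph{$\psi$-variation rough path topology} is defined by the distance
\[
\sigma_\psi(\bX,\bY)=\inf_\ell\Big\{\sup_t|\ell(t)-t|\vee\|\bX-\bY\circ(\ell,\ell)\|_\psi\Big\},
\]
where $\ell$ runs over the increasing bijections of $[0,T]$. For $\psi(r)=r^p$ it is the topology of \cite{BBOS}.

\begin{definition}
The \emph{index} of a gauge is
\[
\kappa(\psi)=\inf\Big\{c>0:\ \int_0^1\exp\Big(-\frac{c\,r^2}{2\psi(r)}\Big)\frac{\md r}r<\infty\Big\}\in[0,\infty].
\]
\end{definition}

Taylor's gauge, equal to $r^2/(2\log\log(1/r))$ near $0$, has index $1$. Every gauge of smaller order has index $0$, and $r^2$ has index $\infty$. Clearly $\kappa(a\psi(b\,\cdot))=ab^2\kappa(\psi)$. Let $q>1$ and $r_j=q^{-j}$. Comparison with the integrals over $[qr_j,q^2r_j]$ and $[r_{j+1},r_j]$ gives
\begin{align}
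\sum_{j\ge0}\exp\Big(-\frac{c\,r_j^2}{2\psi(qr_j)}\Big)&<\infty\qquad\text{if }c>q^4\kappa(\psi),\label{eq:conv}\\
\sum_{j\ge0}\exp\Big(-\frac{c\,r_j^2}{2\psi(r_j)}\Big)&=\infty\qquad\text{if }c<q^{-2}\kappa(\psi).\label{eq:div}
\end{align}
In particular, $\kappa(\psi)<\infty$ implies $\psi(r)=o(r^2)$ as $r\to0$.

\section{Main results: the lifted walk in all variation topologies}

\subsection{The quenched invariance principle}

\begin{theorem}\label{thm:main}
Suppose that Assumption~\ref{ass} holds, and let $\psi$ be a gauge. For almost every $\om$ the following hold under $P_0^\om$.
\begin{enumerate}[(i)]
\item If $\kappa(\psi)=0$, then $\bX^n\Rightarrow\bB$ in the $\psi$-variation rough path topology. More precisely, there is a coupling in which $\|\bX^n-\bB\|_\psi\to0$ in probability.
\item If $\kappa(\psi)>0$ and $\Sigma^2\ne0$, this convergence in law fails, already for the first level.
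\end{enumerate}
\end{theorem}

The case $\psi(r)=r^p$, $p>2$, is \cite[Theorem~2.4]{BBOS} without the hypothesis of a stationary potential. The theorem applies to supercritical percolation in every dimension $d\ge2$, and to all positive ergodic nearest-neighbor conductances with finite mean. It also applies to long-range percolation with all nearest-neighbor edges present and any decay exponent larger than $d+2$. Recall that $\Sigma^2$ is positive definite if $\mathbb E[1/\om(0,x)]<\infty$ for $|x|=1$, see \cite{DFGW,BCKW}.

\subsection{The critical gauges}
A \emph{homogeneous functional} is a continuous function $h:\R^d\times\R^{d\times d}\to[0,\infty)$ with $h(rx,r^2a)=r\,h(x,a)$ for $r>0$. Put
\begin{equation}\label{eq:lambda}
\lambda_h=\sup\Big\{h\Big(z_1,\int_0^1z\otimes\md z\Big)^2:\ z=\Sigma f,\ f_0=0,\ \int_0^1|\dot f|^2\,\md t\le1\Big\}.
\end{equation}
For $h(x,a)=|x|$ this is the largest eigenvalue of $\Sigma^2$.

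\begin{theorem}\label{thm:critical}
Suppose that Assumption~\ref{ass} holds. Let $\psi$ be a gauge and $h$ a homogeneous functional. For almost every $\om$ the following hold under $P_0^\om$.
\begin{enumerate}[(i)]
\item If $\kappa(\psi)<\infty$, then
\[
V_\psi(h(\bX^n))\Rightarrow V_\psi(h(\bB))<\infty\qquad\text{and}\qquad\|\bX^n\|_\psi\Rightarrow\|\bB\|_\psi<\infty .
\]
Moreover $\|n^{-1/2}\chi(\om,X_{n\cdot})\|_\psi\to0$ in probability, and for every $\ve>0$
\begin{equation}\label{eq:taylor}
\lim_{\delta\to0}\limsup_{n\to\infty}P_0^\om\Big(\big|V_\psi^\delta(h(\bX^n))-\kappa(\psi)\lambda_hT\big|>\ve\Big)=0 .
\end{equation}
\item If $\kappa(\psi)=\infty$ and $\Sigma^2\ne0$, then $\|X^n\|_\psi\to\infty$ in probability.
\end{enumerate}
\end{theorem}

As usual, $\chi(\om,X_t)$ is the sum of the increments of the corrector along the path.

\subsection{The moment condition}
The remaining moment assumption cannot be weakened.

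\begin{proposition}\label{prop:necessary}
Suppose that parts (i) and (ii) of Assumption~\ref{ass} hold, that the walk is well defined and does not explode, and that part (iii) fails. Then $|\bX^n_{0,T}|\to\infty$ $P_0^\om$-almost surely, for almost every $\om$.
\end{proposition}

\begin{proof}
We have $|X^n_T|^2-2\operatorname{tr}\mathbb X^n_{0,T}=n^{-1}\sum_{u\le nT}|\Delta X_u|^2$. The transition function of $X$ is symmetric and conservative, so $X$ has stationary increments under the annealed law. They are ergodic, by the argument recalled in Section~\ref{sec:speed}. The sum over a unit of time has mean $\EE[\sum_x\om(0,x)|x|^2]=\infty$, and the ergodic theorem gives the claim.
\end{proof}

\begin{remark}
If $\Sigma^2=0$, the positive statements above still hold, but we do not classify the gauges of positive index. Proposition~\ref{prop:necessary} concerns the It\^o lift only.
\end{remark}

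\section{Martingale approximation after a change of time}

\subsection{The speed measure}\label{sec:speed}
Choose bounded $\R^d$-valued functions $\phi_m$, $m\ge1$, such that the flows $F_m=\chi-\mD\phi_m$ satisfy $\|F_m\|\le2^{-m}$. Define
\[
\theta(\om)=\frac1\Lambda\sum_x\om(0,x)\Big(|x|^2+|\Phi(\om,x)|^2+\sum_{m\ge1}2^m|F_m(\om,x)|^2\Big),
\]
where $\Lambda<\infty$ is such that $\EE\theta=1$. Since $\theta>0$, the probability measure $\pi=\theta\,\PP$ is equivalent to $\PP$. For a field $F$ put
\[
\dv F(\om)=\frac1{\theta(\om)}\sum_x\om(0,x)F(\om,x),\qquad \gamma(F)=\dv|F|^2 .
\]
The purpose of $\theta$ is that, for almost every $\om$,
\begin{equation}\label{eq:pointwise}
\dv1\le\gamma(\Pi)\le\Lambda,\qquad\gamma(\Phi)\le\Lambda,\qquad\gamma(F_m)\le2^{-m}\Lambda .
\end{equation}
We have $\pi(\dv F)=\nu(F)$. For a flow $H$ and a bounded function $f$, the symmetry of $\nu$ gives
\begin{equation}\label{eq:ibp}
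\pi(f\cdot\dv H)=-\tfrac12\,\nu(\mD f\cdot H).
\end{equation}
In particular $\dv\Phi=0$.

Let $Y$ be the walk that starts at $0$ and jumps from $x$ to $y$ at rate $\om(x,y)/\theta(\tau_x\om)$. Denote its law by $P^\om$, and put $P_\pi=\int P^\om\,\pi(\md\om)$ and $\om_t=\tau_{Y_t}\om$. The generator $\cL=\dv\mD$ of $(\om_t)$ is bounded, self-adjoint and nonpositive on $L^2(\pi)$. If $\cL f=0$, then $\mD f=0$, so $x\mapsto f(\tau_x\om)$ is constant on the unique infinite cluster. This constant is a translation invariant function of $\om$, hence deterministic. It follows that under $P_\pi$ the process $(\om_t)$, together with the jumps of $Y$, is stationary and ergodic under every positive time shift. An event of full $P_\pi$-measure has full $P^\om$-measure for almost every $\om$.

Let $\alpha$ be the inverse of $t\mapsto\int_0^t\theta(\om_u)^{-1}\md u$. Then $Y\circ\alpha$ has law $P_0^\om$, and we take $X=Y\circ\alpha$. Since $\pi(1/\theta)=1$, we have $\alpha(t)/t\to1$ almost surely.

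We define the rescaled lift $\bY^n=(Y^n,\mathbb Y^n)$ in the same way as $\bX^n$. \emph{All objects built from $Y$ are rescaled to the time interval $[0,1]$, and for them $n$ ranges over the powers of two.} This loses nothing. For a large integer $n$ let $n'$ be the power of two with $a_n:=n'/n\in[2T,4T)$, and put $\alpha_n(t)=\alpha(nt)/n'$. Then
\begin{equation}\label{eq:timechange}
\bX^n_{s,t}=\big(a_n^{1/2}Y^{n'},\,a_n\mathbb Y^{n'}\big)_{\alpha_n(s),\alpha_n(t)},\qquad\sup_{t\le T}|\alpha_n(t)-t/a_n|\to0\quad\text{a.s.}
\end{equation}

\subsection{Forward and backward martingales}
For a field $F$ let
\[
S^F_t=\sum_{u\le t,\ \Delta Y_u\ne0}F(\om_{u-},\Delta Y_u),\qquad M^F_t=S^F_t-\int_0^t\dv F(\om_u)\,\md u .
\]
By the ergodic theorem, for $F\in L^1(\nu)$,
\begin{equation}\label{eq:ergodic}
\sup_{t\le1}\big|n^{-1}S^F_{nt}-t\,\nu(F)\big|\to0\qquad P_\pi\text{-a.s.}
\end{equation}
If $F\in L^2(\nu)$, then $M^F$ is a square integrable martingale under $P_\pi$ and under almost every $P^\om$, with $\langle M^F\rangle_t=\int_0^t\gamma(F)(\om_u)\,\md u$. Brackets of vector-valued martingales are summed over the coordinates. We call
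\[
\cl M=\tfrac13[M]+\tfrac23\langle M\rangle
\]
the \emph{clock} of a martingale $M$.

Now let $F$ be a flow with values in $\R^{d'}$, and write $S=S^F$ and $M=M^F$. Put $x\wedge y=x\otimes y-y\otimes x$, so that $|x\wedge y|\le2|x||y|$. For a martingale $N$ define
\[
\bbA^F_{s,t}=\sum_{s<u\le t}S_{s,u-}\wedge\Delta S_u,\qquad\bS^F=(S^F,\bbA^F),\qquad I_{s,t}(N)=\int_s^tS_{s,u-}\wedge\md N_u .
\]
By the symmetry of $\nu$, the path on $[0,n]$, run backwards from the environment $\om_n$, has again law $P_\pi$. If $\Xi_{s,t}$ is a functional of the path, let $\Xi^*_{s,t}$ be the same functional of the reversed path on the mirrored interval. For deterministic $s<t$ we have almost surely $S^*_{s,t}=-S_{s,t}$, $\bbA^*_{s,t}=-\bbA_{s,t}$ and $\cl M^*_{s,t}=\cl M_{s,t}$. With $b_u=\dv F(\om_u)$ this gives
\[
M^*_{s,t}=-S_{s,t}-\int_s^tb_u\,\md u,\qquad I^*_{s,t}(M)=-\bbA_{s,t}+\int_s^tS_{u,t}\wedge b_u\,\md u .
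\]
Subtracting these from the corresponding forward expressions, we obtain
\begin{equation}\label{eq:fb}
2S_{s,t}=M_{s,t}-M^*_{s,t},\qquad2\bbA_{s,t}=I_{s,t}(M)-I^*_{s,t}(M)-S_{s,t}\wedge M_{s,t}.
\end{equation}
By Doob's inequality,
\begin{equation}\label{eq:max}
E_\pi\Big[\sup_{t\le n}|S^F_t|^2\Big]\le9n\|F\|^2\qquad\text{if $F$ is a flow or if $\dv F=0$.}
\end{equation}
A further superscript $n$ denotes diffusive rescaling, as in $S^{F,n}_t=n^{-1/2}S^F_{nt}$ and $\bbA^{F,n}_{s,t}=n^{-1}\bbA^F_{ns,nt}$. The identities \eqref{eq:fb} are invariant under it. We drop superscripts when they are clear from the context.

\subsection{An approximation with summable errors}
Let $F$ be a flow with $\gamma(F)\le\beta$ for a constant $\beta>0$. By \eqref{eq:pointwise} and the Cauchy--Schwarz inequality, $\dv F$ is bounded. Hence so is
\[
g_n=(n^{-1}-\cL)^{-1}\dv F .
\]
The flow $H_n=F+\mD g_n$ satisfies $\dv H_n=g_n/n$. Put
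\[
N^n=M^{H_n,n},\qquad G^n_t=n^{-1/2}g_n(\om_{nt}),\qquad R^n_t=\sum_{u\le t}\Delta S^{F,n}_u\wedge G^n_u .
\]
The rescaled processes satisfy
\begin{align}
S_{s,t}-N_{s,t}&=\int_s^tG_u\,\md u-G_{s,t},\label{eq:level1}\\
\bbA_{s,t}-I_{s,t}(N)&=\int_s^tS_{s,u}\wedge G_u\,\md u-S_{s,t}\wedge G_t+R_{s,t}.\label{eq:level2}
\end{align}
The first identity is the definition of $N$. The second follows from the first by summation by parts.

\begin{proposition}\label{prop:approx}
Let $F$ be a flow with $\gamma(F)\le\beta$. Then
\begin{gather}
\sum_nE_\pi\Big[\sup_{t\le1}|G^n_t|^4+\sup_{t\le1}|R^n_t|^2\Big]<\infty,\label{eq:summable}\\
\limsup_nE^\om\big[\cl{N^n}_1\big]\le\beta\qquad\text{for almost every }\om.\label{eq:energy}
\end{gather}
\end{proposition}

\begin{proof}
Write $g=g_n$, $H=H_n$, $g'(\om,x)=g(\tau_x\om)$ and $\epsilon_n=\pi(|g|^2)/n$. By \eqref{eq:ibp}, for bounded $f$,
\begin{equation}\label{eq:weak}
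\frac2n\,\pi(f\cdot g)+\nu(\mD f\cdot\mD g)=-\nu(\mD f\cdot F).
\end{equation}

\textbf{Step 1: $\sum_n\epsilon_n<\infty$.} The choice $f=g$ gives $\|\mD g\|\le\|F\|$. Let $\mu$ be the spectral measure of $-\cL$ at $\dv F$, summed over the coordinates. Then
\[
\int\frac{\mu(\md z)}{n^{-1}+z}=\pi(g\cdot\dv F)=-\tfrac12\nu(\mD g\cdot F)\le\tfrac12\|F\|^2 .
\]
So $\int z^{-1}\mu(\md z)<\infty$. Since $n$ runs over powers of two,
\[
\sum_n\epsilon_n=\int\sum_n\frac n{(1+nz)^2}\,\mu(\md z)\le\int\frac4z\,\mu(\md z)<\infty .
\]

\textbf{Step 2: a weighted energy estimate.} Take $f=|g|^2g$ and put $U=|g|^2+|g'|^2$. Then
\[
\mD f=\tfrac12U\,\mD g+\tfrac12\big((g+g')\cdot\mD g\big)(g+g'),
\]
so $\mD f\cdot\mD g\ge\frac12U|\mD g|^2$ and $|\mD f|\le\frac32U|\mD g|$. Now \eqref{eq:weak} and Young's inequality give
\begin{equation}\label{eq:cacc}
\frac2n\,\pi(|g|^4)+\frac14\,\nu(U|\mD g|^2)\le\frac94\,\nu(U|F|^2)=\frac92\,\pi\big(|g|^2\gamma(F)\big)\le\frac92\,\beta n\epsilon_n .
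\end{equation}
Consider the fields
\[
J_1=\mD|g|^2,\quad J_2=(g+g')\cdot H,\quad J_3=F\wedge(g+g')+\mD g\wedge g,\quad J_4=H\wedge g .
\]
The first three are flows; note that $\mD g\wedge g=g'\wedge g$. The fourth satisfies $\dv J_4=n^{-1}g\wedge g=0$. Each is bounded by $CU^{1/2}(|F|+|\mD g|)$. By \eqref{eq:max} and \eqref{eq:cacc},
\begin{equation}\label{eq:J}
E_\pi\Big[\sup_{t\le n}\big|n^{-1}S^{J_i}_t\big|^2\Big]\le C\beta\epsilon_n,\qquad i=1,\dots,4 .
\end{equation}
We have $|G^n_t|^2=|G_0^n|^2+n^{-1}S^{J_1}_{nt}$, and $E_\pi|G^n_0|^4\le C\beta\epsilon_n$ by \eqref{eq:cacc}. Since $F\wedge g'=J_3-J_4$, we also have $R^n_t=n^{-1}(S^{J_3}_{nt}-S^{J_4}_{nt})$. This proves \eqref{eq:summable}.

\textbf{Step 3: the quenched energy.} Since $\mD g\cdot H=|H|^2-F\cdot H\ge\frac12(|H|^2-|F|^2)$,
\[
\dv J_2=2g\cdot\dv H+\dv(\mD g\cdot H)\ge\tfrac2n|g|^2+\tfrac12\big(\gamma(H)-\gamma(F)\big).
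\]
Thus $\gamma(H)\le\beta+2\dv J_2$, and
\[
E^\om\big[\cl{N^n}_1\big]=\frac1nE^\om\int_0^n\gamma(H)(\om_u)\,\md u\le\beta+2E^\om\big[n^{-1}S_n^{J_2}\big].
\]
By \eqref{eq:J} and Jensen's inequality, the squared $L^2(\pi)$ norms of the last term are summable in $n$. So it tends to zero for almost every $\om$.
\end{proof}

\subsection{Convergence in the uniform norm}
Call a flow \emph{admissible} if each of its coordinates is a linear combination of coordinates of $\Phi$ and $\chi$ and of the gradient of a bounded function. By \eqref{eq:pointwise}, $\gamma(F)$ is then bounded. Put $Q^n_t=\sum_{u\le t}\Delta Y^n_u\otimes\Delta Y^n_u$. Summation by parts gives
\begin{equation}\label{eq:ito}
\mathbb Y^n_{s,t}=\tfrac12\big(Y^n_{s,t}\otimes Y^n_{s,t}+\bbA^{\Pi,n}_{s,t}-Q^n_{s,t}\big).
\end{equation}

\begin{proposition}\label{prop:uniform}
Let $F$ be admissible. For almost every $\om$ the following hold under $P^\om$, in the Skorohod topology.
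\begin{enumerate}[(i)]
\item $S^{\chi,n}\Rightarrow0$.
\item $(S^{F,n},\bbA^{F,n}_{0,\cdot})\Rightarrow(W,\int_0^\cdot W\wedge\md W)$, where $W$ is a linear image of $B$. For $F=\Pi$ and $F=\Phi$ we have $W=B$.
\item $\bX^n_{0,\cdot}\Rightarrow\bB_{0,\cdot}$, as $n\to\infty$ through all integers.
\end{enumerate}
\end{proposition}

\begin{proof}
The processes $S^{\chi,n}$ and $S^{F_m,n}$ differ by at most $2n^{-1/2}\sup|\phi_m|$. Apply Proposition~\ref{prop:approx} to $F_m$, with $\beta=2^{-m}\Lambda$. By \eqref{eq:summable}, $\sup|G^n|\to0$ almost surely. So \eqref{eq:level1}, \eqref{eq:energy} and Doob's inequality give
\[
\limsup_nP^\om\Big(\sup_{t\le1}|S^{\chi,n}_t|>2\ve\Big)\le2^{-m}\Lambda\ve^{-2}.
\]
Letting $m\to\infty$ proves (i).

The process $S^{\Phi,n}$ is a martingale. By the ergodic theorem its predictable covariation tends to $t\Sigma^2$. The same theorem, applied at each fixed truncation level, shows that the Lindeberg term $n^{-1}\int_0^n\dv(|\Phi|^2\mathbf 1_{|\Phi|>\ve\sqrt n})(\om_u)\,\md u$ tends to $0$. These are the hypotheses of the martingale functional central limit theorem \cite{He}, so $S^{\Phi,n}\Rightarrow B$. With (i) we get $S^{F,n}\Rightarrow W$.

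Now apply Proposition~\ref{prop:approx} to $F$. By \eqref{eq:level1}, $(S^{F,n},N^n)\Rightarrow(W,W)$. We use the theorem of Kurtz and Protter \cite[Theorem~2.2]{KP}: if adapted c\`adl\`ag integrands and martingale integrators converge jointly in law, and the expected brackets are bounded, then the stochastic integrals converge jointly with them. By \eqref{eq:energy} it applies to $I_{0,\cdot}(N^n)$. The right side of \eqref{eq:level2} tends to zero uniformly, in probability. This proves (ii).

By \eqref{eq:ergodic}, $Q^n_t\to t(\Sigma^2-2\Gamma)$ uniformly. So \eqref{eq:ito} and It\^o's formula give $\bY^n_{0,\cdot}\Rightarrow\bB_{0,\cdot}$. Part (iii) follows from \eqref{eq:timechange} and Brownian scaling, by passing to subsequences along which $a_n$ converges.
\end{proof}

The limits are continuous. By Skorohod's representation theorem and Chen's relation, for almost every $\om$ there is therefore a coupling in which
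\begin{equation}\label{eq:coupling}
\sup_{s<t\le T}|\bX^n_{s,t}-\bB_{s,t}|\to0\qquad\text{almost surely.}
\end{equation}
We write $Z^{n,\delta}\rightsquigarrow0$ if $\lim_{\delta\to0}\limsup_nP^\om(|Z^{n,\delta}|>\ve)=0$ for almost every $\om$ and every $\ve>0$. Part (ii) implies that for admissible $F$
\begin{equation}\label{eq:modulus}
\sup_{t-s<\delta}|\bS^{F,n}_{s,t}|\rightsquigarrow0 .
\end{equation}

\section{Key lemma: counting fast intervals}\label{sec:key}

In this section intervals have their endpoints in a countable set $\mathbb T\subset[0,1]$ that contains $0$ and $1$. Unless stated otherwise, $\mathbb T$ is the set of dyadic rationals. Let $(\mathcal F_t)$ be a filtration. A \emph{control} is a family of $\mathcal F_t$-measurable variables $w(s,t)\ge0$, $s\le t$, with $w(s,s)=0$ and $w(s,t)+w(t,u)\le w(s,u)$. For a family $\cI$ of nondegenerate intervals, $\#\cI$ denotes the largest number of non-overlapping members of $\cI$.

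\begin{definition}
A random family $\cI$ is \emph{$(v,p)$-rare} for the control $w$ if $\{[s,t]\in\cI\}\in\mathcal F_t$ for all $s<t$, and for every $a\in\mathbb T$
\[
P\big(\text{there is }[s,t]\in\cI\text{ with }s\ge a\text{ and }w(a,s)<v\ \big|\ \mathcal F_a\big)\le p .
\]
\end{definition}

We use two filtrations: that of the environment and the rescaled path, and its analogue for the reversed path. A quantity attached to $[s,t]$ that depends only on the environments and jumps seen during $[s,t]$ is adapted to both.

\begin{lemma}[Key lemma]\label{lem:key}
Let $q>1$, and let $v_j,p_j>0$ satisfy $v_j=O(q^{-2j})$ and $\sum_jp_j<\infty$. Let $w^n$ be controls such that $(w^n(0,1))_n$ is tight under $P^\om$ for almost every $\om$. Suppose that families $\cI^n_j$ satisfy one of the following conditions for all large $j$ and $n$.
\begin{enumerate}[(a)]
\item $\cI^n_j$ is $(v_j,p_j)$-rare for $w^n$ under $P^\om$, for almost every $\om$.
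\item $\cI^n_j$ is $(v_j,p_j)$-rare for $w^n$ under $P_\pi$, in the forward or in the backward direction of time. Moreover $P_\pi(\cI^n_j\ne\emptyset)\le q^{4j}\epsilon_n$, where $\sum_n\epsilon_n<\infty$.
\end{enumerate}
Then, for almost every $\om$ and every $\ve>0$,
\[
\lim_{j_0\to\infty}\limsup_nP^\om\Big(\sum_{j\ge j_0}v_j\,\#\cI^n_j>\ve\Big)=0 .
\]
\end{lemma}

Case (b) is what allows time reversal in a quenched statement. It rests on the last factor in the following bound.

\begin{lemma}\label{lem:count}
Let $\cI$ be $(v,p)$-rare, with $0<p\le1/16$. For $K>0$ and every integer $m\ge64Kp/v$,
\[
P\big(\#\cI>m,\ w(0,1)\le K\big)\le2^{-m}P(\cI\ne\emptyset).
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:key} assuming Lemma~\ref{lem:count}]
Fix an integer $K$ and put $m_j=\lceil64Kp_j/v_j\rceil+j^2$. Then $\sum_jv_jm_j<\infty$. Let $E^n_j=\{\#\cI^n_j>m_j,\ w^n(0,1)\le K\}$. In case (a), $P^\om(E^n_j)\le2^{-j^2}$. In case (b), $P_\pi(E^n_j)\le2^{-j^2}q^{4j}\epsilon_n$ is summable in both indices. Hence $\sum_{j\ge j_0}P^\om(E^n_j)\to0$ as $n\to\infty$, for large $j_0$ and almost every $\om$. In both cases the limit in the statement is at most $\sup_nP^\om(w^n(0,1)>K)$. Let $K\to\infty$.
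\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
By monotone convergence we may assume that $\mathbb T$ is finite. The defining bound then also holds when $a$ is a stopping time. Let $T_0=0$ and
\[
T_{i+1}=\min\{t:[s,t]\in\cI\text{ for some }s\ge T_i\},\qquad\min\emptyset=\infty .
\]
These are stopping times, and $\#\cI\ge i$ if and only if $T_i<\infty$. Put $L=\lfloor1/(16p)\rfloor\ge1/(32p)$. Call step $i$ \emph{short} if $T_{i+1}<\infty$ and $w(T_i,T_{i+1})<Lv$.

On $\{T_i<\infty\}$ define $a_0=T_i$ and $a_{l+1}=\min\{t>a_l:w(a_l,t)\ge v\}$. Suppose that step $i$ is short and is realized by $[s,T_{i+1}]$. Superadditivity forces $s<a_L$. Hence $a_l\le s$ and $w(a_l,s)<v$ for some $l<L$. So, given $\mathcal F_{T_i}$, step $i$ is short with probability at most $Lp\le1/16$.

Suppose that $\#\cI>m$ and $w(0,1)\le K$. At most $K/(Lv)\le m/2$ of the steps $1,\dots,m$ are not short. A union bound over the set of short steps, with successive conditioning, bounds the probability by $2^m16^{-m/2}P(T_1<\infty)$.
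\end{proof}

We now produce rare families. Let $M=M^{H,n}$ for a field $H$ with $\gamma(H)$ bounded. Let $Z=\int_0^\cdot\zeta\cdot\md M$ with $\zeta$ bounded and predictable. Then, under $P_\pi$ and under almost every $P^\om$,
\begin{equation}\label{eq:exp}
P\big(\text{there is }t\ge a\text{ with }|Z_{a,t}|\ge r\text{ and }\cl Z_{a,t}\le v\ \big|\ \mathcal F_a\big)\le2e^{-r^2/(2v)} .
\end{equation}
This is Delyon's inequality \cite{De}, and we recall its proof. For all real $y$ we have $e^{y-y^2/6}\le1+y+y^2/3$, because the difference of the logarithms of the right and left sides has derivative $y^3/(9+9y+3y^2)$. The drift of $\exp(Z-\frac12\cl Z)$ equals this process times a sum, weighted by jump rates, of terms $e^{y-y^2/6}-1-y-y^2/3$. Here $y$ runs over the possible jumps of $Z$. So the process is a positive supermartingale. Apply the maximal inequality, with $\pm(r/v)Z$ in place of $Z$.

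\begin{lemma}\label{lem:rare}
Let $M$ be as above and let $S=S^{F,n}$, both with values in $\R^{d'}$. Let $w$ be a control with $w(s,t)\ge\cl M_{s,t}$, and let $r,v>0$. There is $C=C(d')$ such that the following families are $(v,Ce^{-r^2/(Cv)})$-rare, under $P_\pi$ and under almost every $P^\om$.
\begin{enumerate}[(i)]
\item The intervals with $w(s,t)<v$ and $|M_{s,t}|\ge r/2$.
\item The intervals with $w(s,t)<v$ on which $|M_{s,t}|\ge r/2$ or $|I_{s,t}(M)|\ge r^2/2$. Here we assume that $w(s,t)<v$ implies $\sup_{u\in[s,t]}|S_{s,u}|\le r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $[s,t]$ belong to the family, with $s\ge a$ and $w(a,s)<v$. Then $\cl M_{a,t}\le2v$. If $|M_{s,t}|\ge r/2$, then $|M_{a,u}|\ge r/4$ for $u=s$ or $u=t$. Applying \eqref{eq:exp} to each coordinate proves (i).

In (ii) we have $|S_{a,s}|\le r$, and $|S_{a,u}|\le2r$ on $[a,t]$. Also
\[
I_{s,t}(M)=I_{a,t}(M)-I_{a,s}(M)-S_{a,s}\wedge M_{s,t}.
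\]
So $|M_{a,u}|\ge r/16$ or $|I_{a,u}(M)|\ge r^2/8$, for $u=s$ or $u=t$. On $[a,t]$ the integrand of $I_{a,\cdot}(M)$ equals the bounded predictable process $S_{a,u-}\mathbf 1_{|S_{a,u-}|\le2r}$. Each entry of the integral of this process has clock at most $8r^2v$ on $[a,t]$. Apply \eqref{eq:exp} again.
\end{proof}

\section{The quenched variation estimate}

\begin{proposition}\label{prop:var}
Let $F$ be an admissible flow with values in $\R^{d'}$ and $\gamma(F)\le\beta$. Let $\kappa(\psi)<\infty$. There is $C=C(d')$ such that, for almost every $\om$ and every $K>0$,
\[
\lim_{\delta\to0}\limsup_nP^\om\big(V^\delta_\psi(\bS^{F,n})>K\big)\le\frac{C\beta\,\kappa(\psi)}K .
\]
\end{proposition}

\begin{proof}
Since $\psi(x+y)\le\psi(2x)+\psi(2y)$, it suffices to prove the bound for $|S|$ and for $|\bbA|^{1/2}$ separately, for all gauges of finite index. After dividing $\psi$ by an arbitrary rational number larger than $\kappa(\psi)$, we may assume that $\kappa(\psi)<1$ and prove the bound $C\beta/K$. By right-continuity we need only consider intervals with dyadic endpoints.

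Let $M=M^{F,n}$, and let $N,G,R$ be as in Proposition~\ref{prop:approx}. We measure the error of the approximation by
\[
e(s,t)=\sup_{u\in[s,t]}|G_u|+|R_{s,t}|^{1/2}.
\]
This quantity is adapted in both directions of time. By \eqref{eq:summable} there is a summable sequence $(\epsilon_n)$ such that
\begin{equation}\label{eq:defect}
P_\pi\Big(\sup_{s<t}e(s,t)>r/10\Big)\le r^{-4}\epsilon_n\qquad\text{for all }r>0 .
\end{equation}
Put $r_j=2^{-j}$ and $v_j=\psi(2r_j)/C_1$. By \eqref{eq:conv} we can choose $C_1=C_1(d')\ge1$ so that the numbers $p_j=Ce^{-r_j^2/(Cv_j)}$ of Lemma~\ref{lem:rare} are summable. Note that $v_j=o(r_j^2)$.

\textbf{Step 1: the first level.} Take $w(s,t)=\cl M_{s,t}+\cl N_{s,t}$. This is a control in both directions, and $\limsup_nE^\om[w(0,1)]\le2\beta$ by \eqref{eq:energy}. Consider an interval with $r_j\le|S_{s,t}|<2r_j$. It contributes at most $C_1v_j$ to the variation. This is at most $C_1w(s,t)$ unless $w(s,t)<v_j$. In that case \eqref{eq:level1} and \eqref{eq:fb} show that one of the following holds:
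\begin{enumerate}[(1)]
\item $|N_{s,t}|\ge r_j/2$;
\item $e(s,t)>r_j/10$ and $|M_{s,t}|\ge r_j/2$;
\item $e(s,t)>r_j/10$ and $|M^*_{s,t}|\ge r_j/2$.
\end{enumerate}
Let $\cI_{j,i}$ be the family of all intervals with $w(s,t)<v_j$ and property $(i)$. By Lemma~\ref{lem:rare}(i), $\cI_{j,1}$ satisfies condition (a) of Lemma~\ref{lem:key}. By the same lemma and \eqref{eq:defect}, $\cI_{j,2}$ satisfies condition (b) forwards and $\cI_{j,3}$ satisfies it backwards. On the event $\{\sup_{t-s<\delta}|S_{s,t}|<r_{j_0}\}$,
\begin{equation}\label{eq:split}
V^\delta_\psi(S)\le C_1w(0,1)+C_1\sum_{i=1}^3\sum_{j\ge j_0}v_j\,\#\cI_{j,i}.
\end{equation}
Let $n\to\infty$, then $\delta\to0$ using \eqref{eq:modulus}, and then $j_0\to\infty$. Lemma~\ref{lem:key} and Markov's inequality give the bound for $|S|$. By \eqref{eq:long}, it also follows that $V_\psi(S^{F,n})$ is tight for every gauge of finite index.

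\textbf{Step 2: the area.} Fix a rational $\delta_0>0$ and enlarge the control to
\[
w(s,t)=\cl M_{s,t}+\cl N_{s,t}+V^{\delta_0}_\psi(2S;[s,t])+\beta(t-s).
\]
By Step 1, $w(0,1)$ is tight, and
\begin{equation}\label{eq:wtail}
\lim_{\delta_0\to0}\limsup_nP^\om\big(w(0,1)>K\big)\le C\beta/K .
\end{equation}
Let $j$ be so large that $v_j<\beta\delta_0$. If $w(s,t)<v_j$, then $t-s<\delta_0$. Since $v_j\le\psi(2r_j)$, all increments of $S$ within $[s,t]$ are then smaller than $r_j$. So the hypothesis of Lemma~\ref{lem:rare}(ii) holds in both directions of time.

Consider an interval with $r_j\le|\bbA_{s,t}|^{1/2}<2r_j$ and $w(s,t)<v_j$. If $e(s,t)\le r_j/10$, the right side of \eqref{eq:level2} has norm at most $4r_je(s,t)+e(s,t)^2<r_j^2/2$. Together with \eqref{eq:fb}, this shows that one of the following holds:
\begin{enumerate}[(1)]
\item $|I_{s,t}(N)|\ge r_j^2/2$;
\item $e(s,t)>r_j/10$, and $|I_{s,t}(M)|\ge r_j^2/2$ or $|M_{s,t}|\ge r_j/2$;
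\item $e(s,t)>r_j/10$ and $|I^*_{s,t}(M)|\ge r_j^2/2$.
\end{enumerate}
By Lemma~\ref{lem:rare}(ii) and \eqref{eq:defect}, the three corresponding families again satisfy (a), (b) forwards and (b) backwards. Inequality \eqref{eq:split} holds for them with $|\bbA|^{1/2}$ in place of $S$. Take limits as in Step 1, and finally let $\delta_0\to0$ and use \eqref{eq:wtail}.
\end{proof}

Fix a gauge of finite index. Call a sequence $\Xi^n$ \emph{negligible} if $V^\delta_\psi(b|\Xi^n|)\rightsquigarrow0$ for every $b>0$. Sums of negligible sequences are negligible. Since $\psi(r)=o(r^2)$, we have the following criterion.
\begin{equation}\label{eq:criterion}
\text{If }\sup\sum_{[s,t]}|\Xi^n_{s,t}|^2\text{ is tight and }\sup_{t-s<\delta}|\Xi^n_{s,t}|\rightsquigarrow0,\text{ then }\Xi^n\text{ is negligible.}
\end{equation}
By \eqref{eq:ergodic}, it applies to $(n^{-1}S^{J}_{ns,nt})^{1/2}$ for every nonnegative $J\in L^1(\nu)$. In particular $|Q^n|^{1/2}$ is negligible.

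\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
By \eqref{eq:ito}, $|\bY^n|\le2|\bS^{\Pi,n}|+|Q^n|^{1/2}$. For large $n$, the map $\alpha_n$ sends intervals of length less than $\delta$ to intervals of length less than $\delta/T$. So Proposition~\ref{prop:var} and \eqref{eq:timechange} give, for every gauge of finite index,
\begin{equation}\label{eq:varX}
\lim_{\delta\to0}\limsup_{n\to\infty}P_0^\om\big(V^\delta_\psi(\bX^n)>K\big)\le C\Lambda T\kappa(\psi)/K .
\end{equation}
Let $\kappa(\psi)=0$ and $b\in\mathbb N$. Then $V^\delta_\psi(2b|\bX^n|)\rightsquigarrow0$. We work in the coupling \eqref{eq:coupling}. By lower semicontinuity, $V^\delta_\psi(2b|\bB|)\to0$ in probability as $\delta\to0$. By \eqref{eq:long},
\[
V_\psi(b|\bX^n-\bB|)\le V^\delta_\psi(2b|\bX^n|)+V^\delta_\psi(2b|\bB|)+\frac T\delta\,\psi\big(b\sup|\bX^n-\bB|\big).
\]
So the left side tends to zero in probability. Hence $\|\bX^n-\bB\|_\psi\le1/b$ with probability tending to one.
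\end{proof}

\section{The exact constant at critical gauges}

Theorem~\ref{thm:critical} follows from an upper bound for the walk and a matching lower bound for the limit. We state both, deduce the theorems, and then prove them. Write $\kappa=\kappa(\psi)$.

\begin{proposition}\label{prop:upper}
Let $\kappa<\infty$ and $c>\kappa\lambda_h$. There are nondecreasing processes $A^n$ such that $\sup_{t\le1}|A^n_t-ct|\to0$ almost surely and
\[
\sup\sum_{t-s<\delta}\big(\psi(h(\bY^n_{s,t}))-A^n_{s,t}\big)_+\rightsquigarrow0 .
\]
The supremum is over finite families of non-overlapping intervals.
\end{proposition}

\begin{lemma}\label{lem:lower}
Let $\lambda_h>0$ and $\kappa\in[0,\infty]$. Almost surely, for all $0\le a<b\le T$ and $\delta>0$,
\[
V^\delta_\psi(h(\bB);[a,b])\ge\kappa\lambda_h(b-a).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii) and Theorem~\ref{thm:critical}(ii)]
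Let $\lambda>0$ be the largest eigenvalue of $\Sigma^2$, and let $b>0$ satisfy $b^2<\kappa\lambda T$. Apply Lemma~\ref{lem:lower} with $h(x,a)=|x|/b$ on the intervals where a step path $y$ is constant. We get $V_\psi((B-y)/b)>1$. So, almost surely, $\|B-y\|_\psi\ge b$ for all step paths $y$. The functional $x\mapsto b\wedge\inf_y\|x-y\|_\psi$ is bounded. It is Lipschitz for $\sigma_\psi$, because the set of step paths is invariant under changes of time. It equals $0$ at $X^n$ and $b$ at $B$. This proves Theorem~\ref{thm:main}(ii).

If $\kappa=\infty$, then $V_\psi(B/b)=\infty$ for every $b$. Lower semicontinuity in the coupling \eqref{eq:coupling} gives $\|X^n\|_\psi\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:critical}(i)]
Fix a rational $c>\kappa\lambda_h$. We first transfer Proposition~\ref{prop:upper} to $\bX^n$. Cover $[2T,4T]$ by finitely many intervals $[a',a'']$ with $a'c>a''\kappa\lambda_h$. When $a_n\in[a',a'']$, apply the proposition to $\sqrt{a''}\,h$ with slope $a'c$, compose the resulting process with $\alpha_n$, and add $(1-a'/a_n)ct$. By \eqref{eq:timechange} we obtain nondecreasing processes $A^n$ on $[0,T]$ that converge uniformly to $ct$ and satisfy
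\[
Z^{n,\delta}:=\sup\sum_{t-s<\delta}\big(\psi(h(\bX^n_{s,t}))-A^n_{s,t}\big)_+\rightsquigarrow0 .
\]
Since $V^\delta_\psi(h(\bX^n))\le A^n_{0,T}+Z^{n,\delta}$, the upper bound in \eqref{eq:taylor} follows. The lower bound follows from Lemma~\ref{lem:lower} and lower semicontinuity.

Next define
\[
\Upsilon_\delta(\bX)=cT+\sup\sum_{t-s\ge\delta}\big(\psi(h(\bX_{s,t}))-c(t-s)\big),
\]
where the supremum is over families, possibly empty, of non-overlapping intervals of length at least $\delta$. Such a family has at most $T/\delta$ members. Splitting any family into its long and short intervals gives
\[
V_\psi(h(\bX^n))\le\Upsilon_\delta(\bX^n)+Z^{n,\delta}+(2+2T/\delta)\sup_{t\le T}|A^n_t-ct| .
\]
Hence $\big(V_\psi(h(\bX^n))-\Upsilon_\delta(\bX^n)\big)_+\rightsquigarrow0$. In the coupling \eqref{eq:coupling} we have $\Upsilon_\delta(\bX^n)\to\Upsilon_\delta(\bB)$. Filling the gaps between the long intervals by means of Lemma~\ref{lem:lower}, we see that
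\[
\Upsilon_\delta(\bB)\le V_\psi(h(\bB))+(c-\kappa\lambda_h)T .
\]
Also $V_\psi(h(\bB))\le\liminf_nV_\psi(h(\bX^n))$, and the right side is almost surely finite by \eqref{eq:varX} and \eqref{eq:long}. Letting $c\downarrow\kappa\lambda_h$, we find that $V_\psi(h(\bX^n))\to V_\psi(h(\bB))$ in probability.

Apply this to $h=|\cdot|/b$ for rational $b>0$. By convexity, $V_\psi(|\bB|/b)$ is smaller than $1$ if $b>\|\bB\|_\psi$, and it is larger than $1$ if $b<\|\bB\|_\psi$. So $\|\bX^n\|_\psi\to\|\bB\|_\psi<\infty$ in probability.

Finally, $\chi(\om,X_t)=S^\chi_{\alpha(t)}$. The assertion on the corrector follows from Proposition~\ref{prop:uniform}(i), inequality \eqref{eq:long} and Lemma~\ref{lem:corrector} below.
\end{proof}

\subsection{The corrector is negligible on both levels}

\begin{lemma}\label{lem:corrector}
If $\kappa<\infty$, then $\bS^{\Pi,n}-\bS^{\Phi,n}=(S^{\chi,n},\bbA^{\Pi,n}-\bbA^{\Phi,n})$ is negligible.
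\end{lemma}

\begin{proof}
Let $F=\Phi+F_m=\Pi-\mD\phi_m$ and $\varphi_t=n^{-1/2}\phi_m(\om_{nt})$. Then $Y^n_{s,t}-S^{F,n}_{s,t}=\varphi_{s,t}$ and
\[
\bbA^{\Pi,n}_{s,t}-\bbA^{F,n}_{s,t}=\sum_{s<u\le t}\big(\varphi_{s,u-}\wedge\Delta S^{F,n}_u+\Delta Y^n_u\wedge\varphi_{u,t}\big).
\]
Since jumps of $Y$ have length at least one, it follows that
\[
|\bS^{\Pi,n}_{s,t}-\bS^{F,n}_{s,t}|^2\le C_m\,n^{-1}S^{|\Pi|+|F|}_{ns,nt}.
\]
So this difference is negligible, for each $m$.

Next consider the admissible $\R^{2d}$-valued flow $\tilde F=(\Phi,2^{m/2}F_m)$. By \eqref{eq:pointwise}, $\gamma(\tilde F)\le2\Lambda$ for every $m$. By bilinearity,
\[
|\bS^{F,n}-\bS^{\Phi,n}|\le C2^{-m/4}|\bS^{\tilde F,n}| .
\]
Convexity gives $\psi(ar)\le a\psi(r)$ for $a\le1$. So Proposition~\ref{prop:var}, applied to $\tilde F$, shows that for fixed $b,\ve$ and large $m$
\[
\lim_{\delta\to0}\limsup_nP^\om\big(V^\delta_\psi(b|\bS^{\Pi,n}-\bS^{\Phi,n}|)>\ve\big)\le Cb\,2^{-m/4}\Lambda\kappa/\ve .
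\]
Let $m\to\infty$.
\end{proof}

\subsection{The upper bound}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Fix $\ve\in(0,1)$ and put $\Sigma_\ve=(\Sigma^2+\ve\,\mathrm{Id})^{1/2}$. Constants may depend on $\ve$. Write $\bS=\bS^{\Phi,n}$, and recall that $S=S^{\Phi,n}$ is a martingale.

\textbf{Step 1: reduction to a subadditive norm.} Let $\mathbb G$ be the group of pairs $(x,a)$, with $x\in\R^d$ and $a$ antisymmetric, under the product $(x,a)(x',a')=(x+x',a+a'+x\wedge x')$. Then $\bS_{s,t}\bS_{t,u}=\bS_{s,u}$. Let
\[
\rho(x,a)=\inf\Big\{\|\dot f\|_{L^2[0,1]}:\ z=\Sigma_\ve f,\ z_0=0,\ z_1=x,\ \int_0^1z\wedge\md z=a\Big\}
\]
be the Carnot--Carath\'eodory norm. We use its standard properties \cite[Section~7.5]{FV}. It is continuous, homogeneous under $(x,a)\mapsto(rx,r^2a)$, and comparable to $|(x,a)|$. Moreover $\rho(g^{-1})=\rho(g)$, $\rho(gg')\le\rho(g)+\rho(g')$ and $\rho(x,0)=|\Sigma_\ve^{-1}x|$.

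Define $\lambda_{h,\ve}$ by \eqref{eq:lambda} with $\Sigma_\ve$ in place of $\Sigma$. Since $h$ is uniformly continuous on bounded sets, $\lambda_{h,\ve}\to\lambda_h$ as $\ve\to0$. By definition,
\[
h\big(x,\tfrac12(x\otimes x+a)\big)\le\lambda_{h,\ve}^{1/2}\,\rho(x,a).
\]
Put $b=\lambda_{h,\ve}^{1/2}+\ve$. For every vector $x'$ and every matrix $a'$ we then have
\[
h\big(x+x',\tfrac12((x+x')^{\otimes2}+a+a')\big)\le b\,\rho(x,a)+C|(x',a')| .
\]
Indeed, if $|(x',a')|$ is a small enough multiple of $\rho(x,a)$, this follows from homogeneity and uniform continuity. Otherwise the left side is at most $C|(x',a')|$. By \eqref{eq:ito} and Lemma~\ref{lem:corrector}, $h(\bY^n)$ is therefore at most $b\rho(\bS)$ plus a negligible sequence.

\textbf{Step 2: blocks.} Let $L\le n$ be a power of two and put $t_i=iL/n$. Let $\ell_i$ be the total variation of $S$ on $[t_i,t_{i+1}]$, and let
\[
k_i=\max\big\{\cl{\zeta\cdot S}_{t_i,t_{i+1}}:\ \zeta\in\R^d,\ |\Sigma_\ve\zeta|\le1\big\}.
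\]
The sequences $nk_i$ and $n\ell_i^2$ are stationary and ergodic, and they do not depend on $n$. They are integrable. For $n\ell_i^2$ this holds because $\dv|\Phi|\le\Lambda$ and $M^{|\Phi|}$ is square integrable. As $L\to\infty$, the quadratic form $\zeta\mapsto L^{-1}\cl{\zeta\cdot S^\Phi}_L$ converges in $L^1(P_\pi)$ to $|\Sigma\zeta|^2\le|\Sigma_\ve\zeta|^2$. So we can fix $L$, and then $\varsigma>0$, such that the additive control
\[
w(t_l,t_m)=\sum_{l\le i<m}(k_i+\varsigma\ell_i^2)
\]
satisfies $\max_m|w(0,t_m)-c_0t_m|\to0$ almost surely, with $c_0\le1+\ve$.

For an interval $[s,t]$ let $[s',t']$ be the union of the blocks it contains. If it contains none, read $\rho(\bS_{s',t'})$ and $w(s',t')$ as $0$. The rest of $[s,t]$ consists of at most two pieces, each inside a block. By subadditivity, $\rho(\bS_{s,t})-\rho(\bS_{s',t'})$ is at most $C$ times the total variation of $S$ on these pieces. This error is at most $C\max_i\ell_i\to0$. The sum of its squares over non-overlapping intervals is at most $C\sum_i\ell_i^2$, which is tight. So it is negligible by \eqref{eq:criterion}. We conclude that
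\begin{equation}\label{eq:reduction}
\psi(h(\bY^n_{s,t}))\le\tilde\psi\big(\rho(\bS_{s',t'})\big)+\psi(\Xi^n_{s,t}),\qquad\tilde\psi=\psi\big((1+\ve)b\,\cdot\big),
\end{equation}
with $\Xi^n\ge0$ negligible. Here we used $\psi(x+y)\le\psi((1+\ve)x)+\psi((1+1/\ve)y)$.

\textbf{Step 3: a sharp Gaussian bound.} Let $\eta\in(0,1/3)$. Let $\xi$ be a smooth probability density on $\mathbb G$ supported in $\{\rho\le\eta\}$, and put
\[
\varrho(g)=\int\big(1\wedge\rho(g'g)\big)\,\xi(g')\,\md g' .
\]
Lebesgue measure is invariant under the group, so $\varrho$ is smooth. It is constant outside a compact set, it differs from $1\wedge\rho$ by at most $\eta$, and $|\varrho(gg')-\varrho(g)|\le\rho(g')$. Let $\zeta(g)$ be the gradient at $0$ of $x\mapsto\varrho(g(x,0))$. The last inequality gives $|\Sigma_\ve\zeta(g)|\le1$. By Taylor's formula and the boundedness of $\varrho$, uniformly in $g$,
\begin{equation}\label{eq:expansion}
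|\varrho(g(x,a))-\varrho(g)-\zeta(g)\cdot x|\le C_\eta(|x|^2+|a|).
\end{equation}

Suppose that $\rho(\bS_{t_l,t_m})\ge r$ and $w(t_l,t_m)\le v$. Put $g_i=(r^{-1}S_{t_l,t_i},r^{-2}\bbA_{t_l,t_i})$. Then $\varrho(g_m)-\varrho(g_l)\ge1-2\eta$. Summing \eqref{eq:expansion} over the blocks gives
\[
\sum_{l\le i<m}\zeta(g_i)\cdot S_{t_i,t_{i+1}}\ge(1-2\eta)r-\frac{3C_\eta}r\sum_{l\le i<m}\ell_i^2\ge(1-3\eta)r,
\]
provided that $v/r^2\le\eta\varsigma/(3C_\eta)$. The left side is a stochastic integral with a bounded predictable integrand. Its clock is at most $\sum_{l\le i<m}k_i\le v$. So \eqref{eq:exp} shows that, for such $r$ and $v$ and grid points $a,t$,
\begin{equation}\label{eq:sharp}
P^\om\big(\exists\,t\ge a:\ \rho(\bS_{a,t})\ge r,\ w(a,t)\le v\ \big|\ \mathcal F_a\big)\le2\exp\Big(-\frac{(1-3\eta)^2r^2}{2v}\Big).
\end{equation}

\textbf{Step 4: counting.} We use Section~\ref{sec:key} with $\mathbb T=\{t_i\}$. Put $c_1=\kappa(\tilde\psi)+\ve$, $r_j=q^{-j}$ and $v_j=\tilde\psi(qr_j)/c_1$. Let $\cI_j$ consist of the grid intervals with $w(s,t)<v_j$ and $\rho(\bS_{s,t})\ge r_j$. Let $[s,t]\in\cI_j$, with $s\ge a$ and $w(a,s)<\eta^2v_j$. Then $w(a,t)\le(1+\eta)^2v_j$. Since $\rho(\bS_{s,t})\le\rho(\bS_{a,s})+\rho(\bS_{a,t})$, we have
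\[
\rho(\bS_{a,s})\ge\frac{\eta\,r_j}{1+2\eta}\qquad\text{or}\qquad\rho(\bS_{a,t})\ge\frac{(1+\eta)r_j}{1+2\eta}.
\]
As $v_j=o(r_j^2)$, the bound \eqref{eq:sharp} applies to both cases for large $j$. Hence $\cI_j$ is $(\eta^2v_j,p_j)$-rare under $P^\om$, with
\[
p_j=4\exp\Big(-\frac{(1-3\eta)^2}{(1+2\eta)^2}\,\frac{c_1r_j^2}{2\tilde\psi(qr_j)}\Big).
\]
By \eqref{eq:conv}, $\sum_jp_j<\infty$ if $\eta$ and $q-1$ are small enough.

An interval with $r_j\le\rho(\bS_{s',t'})<qr_j$ satisfies $\tilde\psi(\rho(\bS_{s',t'}))\le c_1v_j$. This is at most $c_1w(s',t')$ unless $[s',t']\in\cI_j$. So Lemma~\ref{lem:key}(a) and \eqref{eq:modulus} give
\[
\sup\sum_{t-s<\delta}\big(\tilde\psi(\rho(\bS_{s',t'}))-c_1w(s',t')\big)_+\rightsquigarrow0 .
\]
Finally, $c_0c_1\le(1+\ve)\big((1+\ve)^2b^2\kappa+\ve\big)$, which is less than $c$ if $\ve$ is small. By \eqref{eq:reduction}, the processes $A^n_t=c_1w(0,t_i)+(c-c_0c_1)t$, for $t_i\le t<t_{i+1}$, have the required properties.
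\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Lemma~\ref{lem:lower}]
We follow Taylor's covering argument. We first show that for $\eta\in(0,1)$ there is $c_\eta>0$ with
\begin{equation}\label{eq:tail}
P\big(h(\bB_{0,1})\ge x\big)\ge c_\eta\exp\Big(-\frac{(1+\eta)x^2}{2\lambda_h}\Big)\qquad\text{for all }x\ge0 .
\end{equation}
Write $B=\Sigma W$ with $W$ a standard Brownian motion. Choose $f$ with $\int|\dot f|^2=1$ for which the quantity in \eqref{eq:lambda} has a value $\lambda'>\lambda_h/(1+\eta)$. Let $\bB^y$ be the lift built from $W+yf$. The mixed terms in its second level are of order $y$, so $h(\bB^y_{0,1})/y\to\sqrt{\lambda'}$ almost surely as $y\to\infty$. Take $y=x\sqrt{(1+\eta)/\lambda_h}$. By the Cameron--Martin formula, for large $x$,
\[
P\big(h(\bB_{0,1})\ge x\big)\ge e^{-y^2/2}\,P\Big(h(\bB^y_{0,1})\ge x,\ \int_0^1\dot f\cdot\md W\le0\Big)\ge\tfrac14e^{-y^2/2}.
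\]
By monotonicity in $x$, this proves \eqref{eq:tail}.

We may assume $\kappa>0$. Let $0<c<\kappa$, and choose $\eta$ and $q>1$ with $\frac{1+\eta}{1-\eta}\,c<q^{-2}\kappa$. Put $r_j=q^{-j}$ and $u_j=\psi(r_j)/(c\lambda_h)$. Let $E_j=\{h(\bB_{\eta u_j,u_j})\ge r_j\}$. By scaling, \eqref{eq:tail} and \eqref{eq:div}, we have $\sum_jP(E_j)=\infty$. Convexity gives $u_{j+1}\le u_j/q$. So if $q^{-k}\le\eta$, the events $E_j$ with $j$ in one residue class modulo $k$ are independent. Hence infinitely many $E_j$ occur, almost surely.

By stationarity and Fubini's theorem, the following holds almost surely. For Lebesgue-almost every $s$ there are arbitrarily small $u$ with
\[
\psi\big(h(\bB_{s+\eta u,s+u})\big)\ge c\lambda_hu .
\]
By Vitali's covering theorem, finitely many disjoint intervals $[s,s+u]\subset(a,b)$ of this kind, with $u<\delta$, have total length arbitrarily close to $b-a$. Thus $V^\delta_\psi(h(\bB);[a,b])\ge c\lambda_h(b-a)$. Let $c\uparrow\kappa$.
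\end{proof}

\section{The Stratonovich lift and the annealed law}

\begin{corollary}
Theorems~\ref{thm:main} and~\ref{thm:critical} remain true if $\mathbb X^n_{s,t}$ is replaced by $\mathbb X^n_{s,t}+\frac12\sum_{s<u\le t}\Delta X^n_u\otimes\Delta X^n_u$ and $\bB$ by the Stratonovich lift of $B$. For both lifts they also hold under the annealed law $\EE[P_0^\om(\cdot)]$.
\end{corollary}

\begin{proof}
The change of lift removes the term $Q^n$ from \eqref{eq:ito}. It adds $\frac12(t-s)(\Sigma^2-2\Gamma)$ to the limit, which turns $\bB$ into the Stratonovich lift. The proofs are otherwise unchanged.

For the annealed law, note that the theorems were deduced from Proposition~\ref{prop:uniform} and from bounds on upper limits of quenched probabilities. These can be integrated over $\om$, by dominated convergence and Fatou's lemma.
\end{proof}

\end{document}
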